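# Computational Limits of Tensor SVD from Planted Clique via Pseudorandom Reductions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Known polynomial-time methods for recovering a rank-one signal from a noisy order-$d$ tensor of dimension $p$ need signal-to-noise ratio $p^{d/4}$, although $p^{1/2}$ suffices statistically. Reductions explaining this gap have started from conjectures about hypergraphs or tensors, and deriving it from planted clique in ordinary graphs has been an open problem. We prove that, for any $d\ge3$ and $\varepsilon>0$, an efficient test at signal-to-noise ratio $p^{d/4-\varepsilon}$ would detect planted cliques of size $c\sqrt n$ in $G(n,1/2)$ with circuits of size $n^{O(\sqrt{\log(1/c)\log\log(1/c)})}$, for infinitely many $n$. The best known exponent has been of order $\log(1/c)$ since 1998. A single quantitative form of the planted clique conjecture therefore gives the conjectured threshold exponents for tensor PCA, tensor SVD, planted dense subhypergraphs and tensor mixed-membership estimation. Our reduction only aims to produce a pseudorandom tensor. We show that a test which notices the difference can be used to count signed subgraphs quickly, and hence to find cliques by a second route.

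## 1 Introduction

Many estimation problems for multiway data come down to extracting a low-rank signal from a noisy tensor. The basic example is the spiked tensor model
$$\mathcal Y=\lambda\,x^{\otimes d}+\mathcal Z, \tag{1}$$
where $d\ge3$, $x\in\mathbb R^p$ is an unknown unit vector, and $\mathcal Z$ has independent $N(0,1)$ entries. Exhaustive search recovers $x$ once $\lambda\gg p^{1/2}$, while all known polynomial-time methods need $\lambda\gtrsim p^{d/4}$ (Richard and Montanari, 2014; Hopkins et al., 2015). The second threshold is the benchmark for tensor methodology. For instance, Agterberg and Zhang (2025) estimate mixed memberships by higher-order orthogonal iteration when $\lambda$ exceeds $p^{3/4}$ by logarithmic and condition-number factors. Their case for near-optimality rests on the lower bound of Zhang and Xia (2018).

That lower bound assumes that planted cliques are hard to detect in random *hypergraphs*, so it explains one tensor problem by another. The corresponding theory for matrices rests on planted clique in ordinary graphs, which has been studied far longer. Luo and Zhang (2020) asked whether the tensor theory can be put on the same footing. Brennan and Bresler (2020) also list tensor PCA among the gaps with no known reduction from ordinary planted clique.

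This paper gives such a reduction, from a quantitative form of the conjecture. Cliques of size $c\sqrt n$ can be detected in time $n^{O(\log(1/c))}$ (Alon et al., 1998). The usual conjecture says that the exponent must diverge as $c\to0$. We need it to diverge somewhat faster than the square root of the known upper bound. We make three contributions.

- We show unconditionally that an efficient test below the tensor threshold would lower the planted clique exponent to $O(\sqrt{\log(1/c)\log\log(1/c)})$ (Theorem 1).
- Assuming that this is impossible, we obtain the threshold $p^{d/4}$ at every order, up to any factor that grows faster than all powers of $\log p$. This covers detection (Theorem 2), tensor SVD (Corollary 1) and mixed-membership estimation (Corollary 2).
- We develop a hardness-versus-randomness method for average-case reductions (Theorem 3). It allows a reduction to output far more noise than its input contains.

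Section 2 states the results, Section 3 applies them to estimation, Section 4 outlines the argument, and Section 5 describes what remains open. All proofs are in the appendices.

### 1.1 Related Work

Reductions from planted clique to matrix problems go back to Berthet and Rigollet (2013) and Ma and Wu (2015); see also Brennan et al. (2018). For tensors, Zhang and Xia (2018), Brennan and Bresler (2020), Luo and Zhang (2022), Han et al. (2022) and Lou et al. (2025) start from versions of hypergraphic planted clique. Bresler and Harbuzova (2026) start from noisy $k$-XOR at its own conjectured threshold. All of these source problems are already of higher order. Lower bounds at $p^{d/4}$ are also known for restricted classes of algorithms, such as sum-of-squares (Hopkins et al., 2017) and low-degree polynomials (Kunisky et al., 2019; Fu and Sohn, 2026).

Frieze and Kannan (2008) and Brubaker and Vempala (2009) build tensors from products of edge signs of a graph, and show that maximizing them finds cliques. The noise in these tensors is strongly dependent, so their results do not apply to (1). Our tensor can be seen as a relative of theirs with many summed indices.

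The proof borrows several ideas. The hybrid argument that turns a distinguisher into a predictor is that of Nisan and Wigderson (1994). Combining it with random and downward self-reducibility follows Impagliazzo and Wigderson (2001). Vertex resampling is used for planted clique by Hirahara and Shimizu (2024) and Nagda and Raghavendra (2025), and the latter also isolate Fourier components of an efficient test. Kunisky and Mao (2026) detect cliques of size $c\sqrt n$ by summing signed subgraph counts over many shapes, and Appendix B uses a simple statistic of this kind. The conversion of signs to Gaussians and the cloning in Appendix C follow Ma and Wu (2015) and Brennan et al. (2018).

### 1.2 Notation and Preliminaries

We write $[p]=\{1,\dots,p\}$, $1_S$ for the indicator vector of $S$, and $\circ$ for the entrywise product. The function $\operatorname{clip}$ truncates a number to $[-1,1]$. Graphs are encoded by $\pm1$ edge variables. The law $G(n,1/2,K)$ is $G(n,1/2)$ with a clique planted on a uniformly random $K$-set.

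Algorithms are randomized Boolean circuits, which may depend on the dimension, and *efficient* means of polynomial size. Our lower bounds therefore apply to all randomized polynomial-time algorithms. Arithmetic and sampling are done to a precision that makes rounding errors superpolynomially small, and we ignore these errors. The *risk* of a test is its type I error plus its largest type II error.

A *gap sequence* is a sequence $\nu=\nu_p\le p^{1/10}$ with $\log\nu/\log\log p\to\infty$. The main example is $\nu=p^{\varepsilon}$.

For $X\in\{\pm1\}^N$, the noisy copy $X^{(\rho)}$ keeps each coordinate with probability $\rho$ and otherwise resamples it uniformly. The operator $T_\rho h(X)=\mathbb E[h(X^{(\rho)})\mid X]$ multiplies monomials of degree $\ell$ by $\rho^\ell$. We use two facts about the uniform measure on the cube.

**(H1)** If $h$ has degree at most $\ell$ and $q\ge2$, then $\|h\|_q\le q^{\ell/2}\|h\|_2$ (O'Donnell, 2014, Theorem 9.21).

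**(H2)** If $h\ge0$, $q<r<1$ and $0\le\rho\le\sqrt{(1-r)/(1-q)}$, then $\|T_\rho h\|_q\ge\|h\|_r$ (Borell, 1982; Mossel et al., 2006). Taking $q=-1$ and $r=1/2$ shows that $\mathbb E[1/T_{1/2}h]\le(\mathbb Eh)^{-2}$ whenever $0\le h\le1$ and $\mathbb Eh>0$.

## 2 Main Results

### 2.1 Technical Assumption

For $c\in(0,1)$, let $\theta(c)$ be the infimum of the numbers $\theta$ with the following property. For infinitely many $n$ there are $K\le c\sqrt n$ and a test of size at most $n^\theta$ that distinguishes $G(n,1/2)$ from $G(n,1/2,K)$ with risk at most $1/10$.

The function $\theta$ is nonincreasing. By a diagonal argument, $\theta(c)\to\infty$ as $c\to0$ if and only if no efficient test succeeds infinitely often with $K=o(\sqrt n)$. This is the usual planted clique conjecture, stated for circuits.

**Assumption 1 (Planted Clique Exponent).**
$$\limsup_{c\to0}\frac{\theta(c)}{\sqrt{\log(1/c)\log\log(1/c)}}=\infty .$$

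**Remark 1 (Strength of the Assumption).** The natural conjecture is $\theta(c)\asymp\log(1/c)$, which is much stronger than Assumption 1. Kunisky and Mao (2026) study this tradeoff and obtain the running time exponent $\log_2(1/c)+O(1)$. The Lovász–Schrijver hierarchy needs order $\log(1/c)$ rounds (Feige and Krauthgamer, 2003). Linear growth is the constant-$c$ analogue of the $n^{\Omega(\log n)}$ hypothesis of Manurangsi et al. (2021), though we know no formal implication between the two.

### 2.2 Computational Lower Bounds

Let $\mathbb P_{S,\mu}$ be the law of a tensor in $\{\pm1\}^{[p]^d}$ with independent entries and mean $\mu1_S^{\otimes d}$. Consider the testing problem
$$H_0:\ \mu=0\qquad\text{versus}\qquad H_1:\ \sqrt p/\nu\le|S|\le\sqrt p,\quad 1/\nu\le\mu\le1. \tag{2}$$

**Theorem 1 (From Tensors to Cliques).** *Fix $d\ge3$ and a gap sequence $\nu$. Suppose that an efficient test for (2) has risk tending to zero along an infinite set $\mathcal I$ of dimensions $p$. Then*
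$$\theta(c)=O\Big(\sqrt{\log(1/c)\log\log(1/c)}\Big)\qquad\text{as }c\to0 .$$

The next result transfers this to the standard models. Their parameters are known to the test, and even a constant advantage is ruled out.

**Theorem 2 (Detection Limits).** *Suppose that Assumption 1 holds. Fix $d\ge3$ and a gap sequence $\nu$. Let $1\le k\le\sqrt p/\nu$ and $0\le\mu\le1/\nu$, and let $S$ be a uniformly random $k$-subset of $[p]$. In each of the following problems, every efficient test has risk at least $1-o(1)$.*

*(a) Testing $\mathcal Z$ against $\mu1_S^{\otimes d}+\mathcal Z$.*

*(b) Testing $\mathcal Z$ against (1), where $x$ is uniform on the sphere and $\lambda\le p^{d/4}/\nu$. The same holds for the spike $x_1\otimes\cdots\otimes x_d$ with independent uniform factors.*

*(c) Testing a $d$-uniform random hypergraph on $[p]$ with edge probability $1/2$ against one in which the edges inside $S$ have probability $1/2+\mu$.*

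**Remark 2 (Optimality).** Since (1) can be solved efficiently when $\lambda$ exceeds $p^{d/4}$ by a polylogarithmic factor, the exponent in (b) is exact. Part (c) gives hardness at the size $p^{1/2-\varepsilon}$ considered by Luo and Zhang (2020), with a planted subhypergraph of density $1/2+p^{-\varepsilon}$ in place of a clique.

### 2.3 Key Tool: Fast Approximation of Signed Subgraph Counts

A *shape* is a simple graph $H$, whose $|H|$ vertices we call *positions*. An *instance* of $H$ consists of a matrix $A^{st}\in\{\pm1\}^{p\times p}$ for each edge $st$ and a vector $z^s\in\{\pm1\}^p$ for each position $s$. We set $A^{ts}=(A^{st})^\top$ and define
$$f_H(A,z)=p^{-|H|/2}\sum_{i\in[p]^{V(H)}}\ \prod_{st\in E(H)}A^{st}_{i_si_t}\prod_{s\in V(H)}z^s_{i_s}.$$
On a uniformly random instance, $\mathbb Ef_H^2=1$. Direct evaluation takes about $p^{|H|}$ operations.

**Theorem 3.** *Suppose that the hypothesis of Theorem 1 holds and that $\theta(c)\to\infty$. Then there is a constant $C$ with the following property. For every $v\ge2$, every shape $H$ with at most $v$ positions, and all large $p\in\mathcal I$, some circuit of size $p^{C\sqrt{v\log v}}$ approximates $f_H$ on a uniformly random instance with mean squared error at most $p^{-4}$.*

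## 3 Application to Tensor SVD and Mixed Memberships

**Corollary 1 (Tensor SVD).** *Suppose that Assumption 1 holds. Consider (1) with $x$ uniform on the sphere and $\lambda\le p^{d/4}/\nu$. Every efficient estimator $\hat x$ of unit norm satisfies $\mathbb E\langle\hat x,x\rangle^2\to0$.*

In the mixed-membership blockmodel of Agterberg and Zhang (2025) one observes $\mathcal S\times_1\Pi_1\times_2\Pi_2\times_3\Pi_3+\mathcal Z$, where the rows of each $\Pi_j$ are probability vectors. Let $\mathcal F(\Delta)$ be the class of such models with two communities and $\Pi_1=\Pi_2=\Pi_3=\Pi\in[0,1]^{p\times2}$ in which:

- each community has a pure node, and $\lambda_{\min}(\Pi^\top\Pi)\ge p/(5\log p)$;
- each matricization of $\mathcal S$ has smallest singular value at least $\Delta$ and condition number at most $2$.

**Corollary 2 (Mixed Memberships).** *Suppose that Assumption 1 holds and $0<\Delta\le p^{-3/4}/\nu$. Every efficient estimator $\widehat\Pi$ satisfies*
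$$\inf_{\mathcal F(\Delta)}\ \mathbb P\Big(\min_{P}\max_i\big\|(\widehat\Pi P-\Pi)_{i\cdot}\big\|\le1/\log p\Big)\to0,$$
*where $P$ ranges over permutation matrices.*

The exponent matches the condition $\Delta\gtrsim p^{-3/4}\sqrt{\log p}$ of Agterberg and Zhang. Our class is slightly larger than theirs, since it allows a factor of $\log p$ in the balance condition on $\Pi$.

## 4 Overview of the Proof of Theorem 3

Fix a shape $H$ and a set $U$ of positions, split into groups $U_1,\dots,U_d$. Given a graph, we read the matrices $A^{st}$ from its edges and set aside $p$ further vertices. The tensor entry indexed by vertices $(a_1,\dots,a_d)$ is essentially $f_H$, with the vectors $z^s$, $s\in U_j$, given by the neighborhood of $a_j$. A clique of size nearly $\sqrt p$ creates a rank-one mean as in (2). However, the $p^d$ entries are functions of only $O(p^2)$ bits, so the noise is far from independent.

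Let $D$ be the assumed test. If $D$ behaves on this tensor as it does on independent noise, then it detects cliques of size $o(\sqrt n)$ efficiently, which is excluded. So $D$ notices the dependence, for every $H$ and $U$. A hybrid argument then predicts one entry from the others, with correlation at least $p^{-b}$. The point is that $b$ does not depend on $H$.

Every other entry differs from the target in some index $a_j$, so it ignores the target's vectors on $U_j$. Call the target's vectors on $U$ *late*, and allow arbitrary preprocessing of everything else. Predicting a count with $u$ late vectors then reduces to evaluating counts with about $(1-1/d)u$ late vectors. The symmetries of $f_H$ turn a weak predictor into an accurate approximation. After $O(\log v)$ rounds, each costing a fixed power of $p$, we have a data structure that answers queries in size $p^{O(\log v)}$. Building it takes $p^{O(\log v)}$ counts of size at most $v$.

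A count with $v+w$ positions is a sum of $p^w$ queries to this data structure. The exponent $\tau(v)$ for computing counts thus satisfies
$$\tau(v+w)\le\max\{\tau(v),w\}+O(\log v),$$
which gives $\tau(v)=O(\sqrt{v\log v})$. Theorem 1 follows because counts with $v\asymp\log(1/c)$ positions detect cliques of size $c\sqrt n$.

## 5 Discussion

We have derived the computational threshold for tensor SVD from a hypothesis about ordinary random graphs. The useful shape $H$ depends on the size of the test, and a more expensive test calls for a larger shape. The same approach may apply to other problems whose instances seem to need more randomness than a graph can supply.

Two questions remain open. First, we do not obtain the result from the qualitative conjecture $\theta(c)\to\infty$ alone, because our recursion loses a fixed power of $p$ in each of unboundedly many rounds. Second, we do not prove hardness for exact hypercliques. For $d\ge3$ these can be detected by exhaustive search in time $p^{O((\log p)^{1/(d-1)})}$. A conventional reduction from planted clique to that problem would therefore give an $n^{O(\sqrt{\log n})}$ algorithm for planted clique.

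## Appendix A: Proof of Theorem 3

Let $D$ be the test of Theorem 1, and set
$$L=8d+12,\qquad M=2L+2d+3.$$
Throughout, $p\in\mathcal I$ is large. Constants in $O(\cdot)$ and the meaning of "large" may depend on the shape. The constants $b$, $b'$ and $C_1$ below depend only on $d$ and on the exponent in the size of $D$.

### A.1 Two-Phase Algorithms

Let $U\subseteq V(H)$. A *two-phase algorithm* for $(H,U)$ is a pair of circuits. The first reads $A$ and $(z^s)_{s\notin U}$ and produces a string. The second reads that string and $(z^s)_{s\in U}$ and outputs a number $\phi$. Its *cost* is $(\alpha,\beta)$ if the two sizes are at most $\alpha\ge1$ and $\beta\ge1$.

On a uniformly random instance, the algorithm is an *evaluator* if $\mathbb E(\phi-f_H)^2\le p^{-2M}$. It is a *predictor with correlation $\delta$* if $|\phi|\le1$ and $\mathbb E[\phi f_H]=\delta$. A *one-phase evaluator* is a single circuit with the evaluator's guarantee.

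**Lemma 1 (Restriction).** *Let $W\subseteq V(H)$.*

*(a) An evaluator of cost $(\alpha,\beta)$ for $(H-W,V(H)\setminus W)$ gives a one-phase evaluator for $H$ of size $O(\alpha+p^{|W|+2}\beta)$.*

*(b) A one-phase evaluator of size $\alpha$ for $H-W$ gives an evaluator for $(H,W)$ of cost $(p^{|W|+3}\alpha,\ p^{|W|+3})$.*

*(c) A predictor for $(H-W,U\setminus W)$ with correlation $\delta$ gives a predictor for $(H,U)$ with correlation $\delta p^{-|W|/2}$, at an additional cost of $O(p^2)$.*

*Proof.* Summing first over the positions outside $W$ gives
$$f_H(A,z)=p^{-|W|/2}\sum_{i\in[p]^W}\epsilon_i\,f_{H-W}(A,z^{(i)}), \tag{3}$$
where
$$\epsilon_i=\prod_{s\in W}z^s_{i_s}\prod_{st\in E(H[W])}A^{st}_{i_si_t},\qquad z^{(i),t}=z^t\circ\prod_{s\in W:\ st\in E(H)}A^{st}_{i_s\cdot}.$$
Each $(A,z^{(i)})$ is a uniform instance of $H-W$, and none of them depends on $z^W=(z^s)_{s\in W}$. Given all variables other than $z^W$, the signs $\epsilon_i$ are orthonormal. Replacing each count in (3) by an evaluator's output therefore leaves the mean squared error at most $p^{-2M}$.

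For (a), run the first phase once and the second phase $p^{|W|}$ times. For (b), compute all $p^{|W|}$ estimates in the first phase and form the signed sum in the second. For (c), take $i=(1,\dots,1)$ and output $\epsilon_i\phi(A,z^{(i)})$. By orthonormality, it is correlated only with the $i$th term of (3). ∎

### A.2 From Prediction to Evaluation

**Lemma 2.** *For every $b$ there is $b'=b'(b,M)$ such that a predictor for $(H,U)$ with correlation $\delta\ge p^{-b}$ and cost $(\alpha,\beta)$ gives an evaluator of cost $(p^{b'}\alpha,p^{b'}\beta)$.*

*Proof.* Write $X=(A,z)$ and $h(X)=\mathbb E[\phi\mid X]$. The instance consists of $m=|H|+|E(H)|$ blocks, namely its vectors and matrices. Let $\Gamma$ be the group generated by three kinds of moves:

1. negating one block;
2. negating both $z^s_x$ and the row $A^{st}_{x\cdot}$, for an edge $st$, an endpoint $s$ and an index $x$;
3. permuting the indices at one position, in all blocks where it appears.

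These moves preserve the uniform measure. Moreover $f_H(gX)=\chi(g)f_H(X)$ for a character $\chi:\Gamma\to\{\pm1\}$, which is $-1$ on moves of the first kind and $1$ on the others. The first two kinds generate an abelian normal subgroup, so a uniform $g\in\Gamma$ is obtained by composing uniform sign changes with uniform permutations. Put $\bar h(X)=\mathbb E_g[\chi(g)h(gX)]$. Then
$$|\bar h|\le1,\qquad \bar h(gX)=\chi(g)\bar h(X),\qquad \mathbb E[\bar hf_H]=\delta .$$

By moves of the first kind, every monomial of $\bar h$ has odd degree in every block. So it has degree at least $m$, with equality only if it contains one variable from each block. By moves of the second kind, such a monomial uses the same index at position $s$ in all blocks. It is therefore a monomial of $f_H$. By moves of the third kind, all these monomials have the same coefficient. Hence the part of $\bar h$ of degree at most $m$ is exactly $\delta f_H$.

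Solve the Vandermonde system $\sum_{j=1}^mc_j(j/m)^\ell=1\{\ell=m\}$, $m\le\ell<2m$, and put $C_H=\sum_j|c_j|\ge1$. For $0<\rho<1$, the operator $\rho^{-m}\sum_jc_jT_{j\rho/m}$ fixes degree $m$ and annihilates degrees $m+1,\dots,2m-1$. It multiplies each higher degree by a number of modulus at most $C_H\rho^m$. Choosing $\rho^m=\delta p^{-M}/(2C_H)$ gives
$$\Big\|\rho^{-m}\sum_jc_jT_{j\rho/m}\bar h-\delta f_H\Big\|_2\le\delta p^{-M}/2 .$$

The value $T_{j\rho/m}\bar h(X)$ is the conditional mean of $\chi(g)\phi(gX^{(j\rho/m)})\in[-1,1]$. Estimate it from $R=\lceil(2C_Hp^M/\delta)^4\rceil$ independent samples. This adds a root mean squared error of at most $C_H\rho^{-m}R^{-1/2}\le\delta p^{-M}/2$. Dividing by $\delta$, which is built into the circuit, gives an evaluator.

Both the noise and the group act block by block, so the first phases of all $mR$ calls can be run before $(z^s)_{s\in U}$ is read. Since $mR=O(p^{4(b+M)})$, the cost is as stated. ∎

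### A.3 The Reduction

Fix $(H,U)$ with $|U|\ge dL$. Split $U$ into groups $U_1,\dots,U_d$, each of size at least $\lfloor|U|/d\rfloor\ge L$. Form $H^+$ by adding a set $J$ of $L$ new positions, adjacent to each other and to all of $H$. Let $r=|H^+|$.

Let $X$ be a graph on $n=(r+1)p$ vertices. Divide them into a class $V_0$ and classes $V_s$, $s\in V(H^+)$, each identified with $[p]$. Let $A^{st}$ be the matrix of edge variables between $V_s$ and $V_t$. Let $g^s_a\in\{\pm1\}^p$ be the vector of edge variables from $a\in V_0$ to $V_s$. For $\mathbf a=(a_1,\dots,a_d)\in[p]^d$ define
$$B_{\mathbf a}=p^{-r/2}\sum_{i\in[p]^{V(H^+)}}\ \prod_{st\in E(H^+)}A^{st}_{i_si_t}\ \prod_{j=1}^d\prod_{s\in U_j}g^s_{a_j}(i_s).$$
Put $\gamma=\nu^{-1/2}$. The reduction outputs a sign tensor $\mathcal Y$ whose entries are independent given $X$, with means $\operatorname{clip}(\gamma B_{\mathbf a})$.

Suppose that $X$ has a clique planted on a fixed set $S$, and write $S_s=S\cap V_s$ and $k_s=|S_s|$. Call $S$ *typical* if $\sqrt p\,\nu^{-1/(2r)}\le k_s\le\sqrt p$ in all $r+1$ classes. The null case is $S=\emptyset$. Define
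$$\zeta=\prod_{s\in V(H^+)}\frac{k_s}{\sqrt p},\qquad \zeta_{\mathbf a}=\zeta\cdot1\{\mathbf a\in S_0^d\}.$$
For typical $S$ we have $\nu^{-1/2}\le\zeta\le1$, so $\mathbb P_{S_0,\gamma\zeta}$ belongs to the alternative in (2).

We realize $X$ by drawing a uniformly random graph $\mathring X$ and setting the edges inside $S$ to $+1$. The blocks of $\mathring X$ are written $\mathring A$ and $\mathring g$.

**Lemma 3 (Structure of the Entries).** *Let $S$ be empty or typical. For each $\mathbf a$ there is a random variable $N_{\mathbf a}$ such that*
$$\|B_{\mathbf a}-\zeta_{\mathbf a}-N_{\mathbf a}\|_2=O(p^{-2d-3}),\qquad \mathbb E|\gamma B_{\mathbf a}-\operatorname{clip}(\gamma B_{\mathbf a})|=O(p^{-2d-3}). \tag{4}$$
*It is a sum of $O(p^{2L})$ terms $w\,\xi\,f_{H'}(\mathring A,z)$. In each term, $w\in(0,1]$ is a constant, $\xi$ is a product of $O(1)$ edge variables of $X$, and $H'$ is obtained from $H$ by deleting fewer than $L$ positions. The vectors are*
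$$z^t=\sigma^t\circ\prod_{s\in Q:\ st\in E(H^+)}\mathring A^{st}_{i_s\cdot}\ \circ\ \mathring g^t_{a_j}, \tag{5}$$
*where $Q=V(H^+)\setminus V(H')$, the indices $(i_s)_{s\in Q}$ and the sign vectors $\sigma^t$ are fixed, and the last factor is present only when $t\in U_j$. In each term, $(\mathring A,z)$ is a uniform instance of $H'$.*

*Proof.* For $P\subseteq V(H^+)$, let $B^P_{\mathbf a}$ be the part of $B_{\mathbf a}$ coming from tuples $i$ with $\{s:i_s\in S_s\}=P$. Call a position *exposed* if the monomial of such a tuple contains an edge at that position which does not lie inside $S$. This depends only on $P$ and $\mathbf a$. Every position outside $P$ is exposed. Let $e(P)$ be the number of exposed positions in $P$.

Two of these monomials are equal if their tuples agree at all exposed positions, and are orthogonal otherwise. Since $k_s\le\sqrt p$,
$$\mathbb E(B^P_{\mathbf a})^2=p^{-r}\prod_{s\notin P}(p-k_s)\prod_{s\in P\text{ exposed}}k_s\prod_{s\in P\text{ not exposed}}k_s^2\ \le\ p^{-e(P)/2}. \tag{6}$$

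Suppose that $|P|\ge L$ and $P\ne V(H^+)$. If $J\subseteq P$, then all of $J$ is exposed. Otherwise some position of $J$ lies outside $P$, and all of $P$ is exposed. In both cases $e(P)\ge L$.

Next suppose that $P=V(H^+)$. If some $a_j\notin S_0$, then all of $U_j$ is exposed and again $e(P)\ge L$. If $\mathbf a\in S_0^d$, then $B_{\mathbf a}^P=\zeta$. Since $L/4=2d+3$, the first bound in (4) holds with $N_{\mathbf a}=\sum_{|P|<L}B^P_{\mathbf a}$.

By (6), $\|B_{\mathbf a}\|_2\le2^r$. Also $B_{\mathbf a}$ has degree at most $r^2$ in the edges not inside $S$. Let $q=\lceil(2d+3)\log p\rceil$. By (H1) and the definition of a gap sequence, $\|\gamma B_{\mathbf a}\|_q\le\gamma2^rq^{r^2/2}\le1/e$. The second bound in (4) follows from $|y-\operatorname{clip}(y)|\le|y|^q$.

It remains to expand $B^P_{\mathbf a}$ for $|P|<L$. Put $Q=P\cup J$ and $H'=H^+-Q$. Fix $(i_s)_{s\in Q}$ consistently with $P$, in one of at most $p^{2L}$ ways. Let $\xi$ be the product of the edge variables that involve no position of $H'$.

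The remaining indices satisfy $i_t\notin S_t$, so all edges touching them agree with $\mathring X$. The sum over these indices is $p^{-|Q|/2}\xi f_{H'}(\mathring A,z)$, where $z$ is given by (5) with the indicator of $[p]\setminus S_t$ in place of $\sigma^t$. This indicator is the average of two sign vectors. As $f_{H'}$ is linear in each $z^t$, we obtain $2^{|H'|}$ terms of the stated form.

Finally, fix $s_0\in J$. Each $z^t$ contains the factor $\mathring A^{s_0t}_{i_{s_0}\cdot}$. These factors are uniform and independent of each other and of the rest of the instance, so the instance is uniform. ∎

### A.4 From a Test to a Predictor

**Lemma 4.** *There is a constant $b$ with the following property. Let $|U|\ge dL$. Suppose that every pair $(H',U')$, with $H'$ an induced subgraph of $H$ and $|U'|\le(1-\frac1{2d})|U|$, has an evaluator of cost $(\alpha,\beta)$. Then $(H,U)$ has a predictor with correlation at least $p^{-b}$ and cost $(p^b\alpha,p^b\beta)$.*

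*Proof.* **Step 1: The test notices the dependence.** Given $S$, let $\mathcal Y^*\sim\mathbb P_{S_0,\gamma\zeta}$ be independent of everything else. We claim that for every large $p\in\mathcal I$, some empty or typical $S$ satisfies
$$\big|\mathbb P(D(\mathcal Y)=1)-\mathbb P(D(\mathcal Y^*)=1)\big|>1/p. \tag{7}$$

Suppose that this fails for infinitely many $p\in\mathcal I$. Let $K=\lceil2(r+1)\sqrt p\,\nu^{-1/(2r)}\rceil$, so that $K=o(\sqrt n)$. Each class meets a uniform $K$-set in a hypergeometric number of vertices with diverging mean. By Chebyshev's inequality, such a set is typical with probability $1-o(1)$. Along those $p$, the efficient test $X\mapsto D(\mathcal Y)$ then distinguishes $G(n,1/2)$ from $G(n,1/2,K)$ with risk $o(1)$. This makes $\theta$ bounded, a contradiction.

Fix $S$ satisfying (7) and build it into the circuits below.

**Step 2: A hybrid argument.** Order the $p^d$ entries. Consider the tensors that take an initial segment of entries from $\mathcal Y$ and the rest from $\mathcal Y^*$. Two consecutive ones, differing at an entry $\mathbf a$, have acceptance probabilities more than $p^{-d-1}$ apart.

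Fill in all other entries as in these two tensors. Let $\psi$ be half the difference between the outputs of $D$ when entry $\mathbf a$ is set to $+1$ and to $-1$. Given $X$, the entries are independent, so
$$\big|\mathbb E\big[\psi\cdot(\operatorname{clip}(\gamma B_{\mathbf a})-\gamma\zeta_{\mathbf a})\big]\big|>p^{-d-1}. \tag{8}$$

**Step 3: Simulating the other entries.** Call the vectors $\mathring g^t_{a_j}$, for $t\in U_j$ and $j\in[d]$, *late*. Call all other variables of $\mathring X$ *early*.

Let $\mathbf a'\ne\mathbf a$, and choose $j$ with $a'_j\ne a_j$. Consider a term of $N_{\mathbf a'}$. Its matrices are early. By (5), its vector $z^t$ is a function of early variables unless $t$ belongs to $U'=(U\setminus U_j)\cap V(H')$. Moreover,
$$|U'|\le|U|-\lfloor|U|/d\rfloor\le\Big(1-\frac1{2d}\Big)|U|.$$
We may therefore apply the evaluator for $(H',U')$, running its first phase on early variables only. Summing over the terms gives $\widehat N_{\mathbf a'}$ with
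$$\|\widehat N_{\mathbf a'}-N_{\mathbf a'}\|_2=O(p^{2L-M})=O(p^{-2d-3}).$$

Define $\hat\psi$ like $\psi$, except that each entry $\mathbf a'$ taken from $\mathcal Y$ is drawn with mean $\operatorname{clip}(\gamma\zeta_{\mathbf a'}+\gamma\widehat N_{\mathbf a'})$. By (4) and a union bound over entries, we can couple the two so that $\mathbb P(\hat\psi\ne\psi)=O(p^{-d-3})$. The second factor in (8) is bounded by $2$, so replacing $\psi$ by $\hat\psi$ changes (8) by $O(p^{-d-3})$. Applying (4) to $\mathbf a$ and using $\gamma\le1$, we get
$$|\mathbb E[\hat\psi N_{\mathbf a}]|\ge p^{-d-1}/2 .$$
Hence some term of $N_{\mathbf a}$ satisfies
$$\big|\mathbb E[\hat\psi\,\xi\,f_{H'}(\mathring A,z)]\big|\ge p^{-d-2L-2}. \tag{9}$$

**Step 4: Embedding an instance.** Fix this term and some $s_0\in J$. Given a uniform instance $(A',z')$ of $H'$, construct $\mathring X$ as follows. Use $A'$ for the blocks indexed by edges of $H'$. For each $t\in V(H')$ reserve one vector: the late vector $\mathring g^t_{a_j}$ if $t\in U_j$, and the row $\mathring A^{s_0t}_{i_{s_0}\cdot}$ if $t\notin U$. Draw all other variables uniformly. Then choose each reserved vector so that (5) gives $z^t=z'^t$.

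The resulting graph $\mathring X$ is uniform, and its early variables do not depend on $(z'^t)_{t\in U}$. By (9), one of $\pm\hat\psi\xi$ is a predictor for $(H',U\cap V(H'))$ with correlation at least $p^{-d-2L-2}$. Fewer than $L$ positions were deleted from $H$, so Lemma 1(c) gives a predictor for $(H,U)$ with correlation at least $p^{-d-3L}$.

This predictor makes $O(p^{d+2L})$ calls to evaluators and two calls to $D$. Its remaining work has size $O(p^{d+2L+3})$. None of these exponents depends on $H$. ∎

### A.5 Putting It All Together

*Proof of Theorem 3.* Let $u\ge2$. Suppose that every shape with at most $u$ positions has a one-phase evaluator of size $p^\tau$. Put $e_\ell=dL+3+\ell(b+b')$. We claim that every pair $(H,U)$ with
$$|H|\le u,\qquad |U|<dL\Big(1-\frac1{2d}\Big)^{-\ell}$$
has an evaluator of cost $(p^{\tau+e_\ell},p^{e_\ell})$.

If $|U|<dL$, this is Lemma 1(b), which settles $\ell=0$. If $|U|\ge dL$, the claim for $\ell-1$ supplies the evaluators required by Lemma 4, and Lemma 2 turns the resulting predictor into an evaluator. Only finitely many pairs are involved, so the claim holds for all large $p\in\mathcal I$.

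Taking $\ell=\lceil2d\log u\rceil$ covers every $U$. By Lemma 1(a), every shape with at most $u+w$ positions then has a one-phase evaluator of size
$$p^{\max\{\tau,w\}+C_1\log u}.$$

Now let $w=\lceil\sqrt{v\log v}\rceil$. Direct summation evaluates shapes with at most $w$ positions in size $p^{w+1}$. Apply the last bound with $u=w,2w,\dots$ for as long as $u<v$. After at most $v/w$ steps, all shapes with at most $v$ positions have one-phase evaluators with exponent at most
$$w+1+(v/w)\,C_1\log v=O(\sqrt{v\log v}).$$
Their mean squared error is at most $p^{-2M}\le p^{-4}$. ∎

## Appendix B: Proof of Theorem 1

Theorem 3 concerns uniform instances only. The following lemma shows that its circuits stay accurate when a sufficiently small clique is present.

**Lemma 5.** *Let $\theta_0\ge4$ and $\theta(c')>\theta_0+1$. Let $\mathcal B$ be a test of size at most $n^{\theta_0}$ that accepts $G(n,1/2)$ with probability $o(1)$ along a sequence of $n$. Along this sequence,*
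$$\max_{K'\le c'\sqrt n}\ \mathbb P_{X\sim G(n,1/2,K')}\big(\mathcal B(X^{(1/2)})=1\big)\to0 .$$

*Proof.* Suppose that for infinitely many $n$, some $K'$ gives probability at least $\eta>0$. Let $\mathcal B$ first permute the vertices at random. The probability is then the same for every location $S$ of the clique.

Fix $S$. Let $h(y)$ be the probability that $\mathcal B$ accepts $X^{(1/2)}$, given that the edges of $X^{(1/2)}$ not inside $S$ equal $y$. Then $0\le h\le1$ and $\mathbb Eh\ge\eta$. The acceptance probability given $X$ is $q(X)=T_{1/2}h$, evaluated at the corresponding edges of $X$. By (H2), $\mathbb E[1/q]\le\eta^{-2}$.

Run $\mathcal B$ on $R=\lceil20/\eta^2\rceil$ independent noisy copies of $X$, and accept if any run accepts. The type I error is $o(1)$. The type II error is $\mathbb E(1-q)^R\le\mathbb E[1/(Rq)]\le1/20$. This test has size at most $n^{\theta_0+1}$, which contradicts $\theta(c')>\theta_0+1$. ∎

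*Proof of Theorem 1.* If $\theta$ is bounded there is nothing to prove, so assume that $\theta(c)\to\infty$. Fix a small $c$. Put $v=\lceil5\log_2(1/c)\rceil$, $n=vp$ with $p\in\mathcal I$, and $K=\lfloor c\sqrt n\rfloor$.

**Step 1: A statistic that detects the clique.** Divide the vertices of $X$ into $v$ classes of size $p$, with blocks $A^{st}$. Let $\mathcal H$ be the set of shapes on $[v]$ in which position $1$ is adjacent to all others, so that $|\mathcal H|=2^{\binom{v-1}2}$. Define
$$F_H(X)=f_H(A,\mathbf 1),\qquad F=|\mathcal H|^{-1/2}\sum_{H\in\mathcal H}F_H,$$
where $\mathbf 1$ means that every vector is all ones. All monomials of $F$ are distinct, so $\mathbb EF^2=1$ under the null.

Under $G(n,1/2,K)$, with probability $1-o(1)$ each class contains $k_s=(1+o(1))c\sqrt{p/v}\le\sqrt p$ clique vertices. Condition on such a clique and split $F=\sum_{P\subseteq[v]}F^P$ as in Lemma 3. The calculation (6) applies to each $F_H$ and gives $\|F_H\|_2\le2^v$. Each $H\in\mathcal H$ is connected, so $e(P)\ge1$ unless $P$ is empty or equal to $[v]$. All other $P$ thus contribute $O(p^{-1/4})$ in $L^2$. Moreover $\mathbb E(F^\emptyset)^2\le1$, and
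$$F^{[v]}=(1+o(1))\Lambda,\qquad \Lambda=|\mathcal H|^{1/2}(c/\sqrt v)^v .$$
For small $c$ we have $\Lambda>100$, because
$$\log_2\Lambda\ge\tfrac14(v-1)(v-2)-\tfrac15v^2-\tfrac12v\log_2v\to\infty .$$
By Chebyshev's inequality, for large $p$,
$$\mathbb P_{\rm null}(F>40)+\mathbb P_{\rm planted}(F\le60)\le1/100. \tag{10}$$

**Step 2: Evaluating $F_H$ under the null.** Draw uniform vectors $z^1,\dots,z^v$. For each $s$, pick one edge $st$ of $H$ and multiply row $x$ of $A^{st}$ by $z^s_x$, for every $x$. The resulting matrices $\tilde A$ satisfy $f_H(\tilde A,z)=F_H(X)$, and $(\tilde A,z)$ is uniform under the null. Theorem 3 therefore gives estimates $\widehat F_H$ of size $p^{O(\sqrt{v\log v})}$ with null mean squared error at most $p^{-4}$.

Let $\mathcal B$ compute every $F_H$ by direct summation and accept if $|\widehat F_H-F_H|>1/p$ for some $H\in\mathcal H$. It accepts the null with probability $o(1)$ and has size at most $n^{\theta_0}$, for some $\theta_0=\theta_0(v)\ge4$. Choose a constant $\pi\in(0,1/2)$ with $\theta(2\pi c)>\theta_0+1$. The test $\mathcal B$ is used only in the analysis.

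**Step 3: Evaluating $F$ under both hypotheses.** Keep each vertex of $X$ independently with probability $\pi$, and resample every edge with an endpoint that is not kept. Call the result $X_1$, and let $X'=X_1^{(1/2)}$.

Under the null, $X'$ is uniform. Under the alternative, $X_1\sim G(n,1/2,K')$ given $K'$, where $K'\sim\mathrm{Bin}(K,\pi)$ is at most $2\pi c\sqrt n$ with probability $1-o(1)$. By Lemma 5, under either hypothesis,
$$\max_{H\in\mathcal H}|\widehat F_H(X')-F_H(X')|\le1/p\qquad\text{with probability }1-o(1). \tag{11}$$

Each monomial of $F_H$ touches exactly $v$ vertices and $|E(H)|$ edges. Consequently
$$G(X')=|\mathcal H|^{-1/2}\sum_{H\in\mathcal H}\pi^{-v}2^{|E(H)|}F_H(X')$$
satisfies $\mathbb E[G(X')\mid X]=F(X)$.

Given the clique and the kept vertices, the edges of $X'$ are independent, with nonnegative means no larger than those of $X$. The coefficients of $F_H$ are positive. For the cliques considered in Step 1, and under the null, it follows that $\mathbb EF_H(X')^2\le\mathbb EF_H(X)^2\le4^v$. So $\mathbb EG(X')^2$ is bounded by a constant depending only on $v$ and $\pi$.

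Average $G$ over a sufficiently large constant number of independent copies of $X'$, using $\widehat F_H$ in place of $F_H$. By Chebyshev's inequality and (11), the result is within $10$ of $F(X)$ with probability at least $49/50-o(1)$ under either hypothesis. Accept when it exceeds $50$. By (10), the risk is below $1/10$ for large $p\in\mathcal I$.

This test makes a constant number of calls to the circuits of Theorem 3. Hence $\theta(c)=O(\sqrt{v\log v})$, with a constant that does not depend on $c$. ∎

## Appendix C: Proofs of Theorem 2 and the Corollaries

We use Gaussian cloning. Suppose that $\mathcal W=\mathcal T+\mathcal Z$, and let $\mathcal Z_1,\dots,\mathcal Z_m$ be fresh noise tensors with average $\bar{\mathcal Z}$. A covariance calculation shows that the tensors $\mathcal W/\sqrt m+\mathcal Z_j-\bar{\mathcal Z}$ are independent copies of $\mathcal T/\sqrt m+\mathcal Z$.

*Proof of Theorem 2.* **(a)** Suppose that an efficient test $D_0$ has risk at most $1-\eta$ for infinitely many $p$, where $\eta>0$ is fixed. We construct an efficient test for (2), with gap sequence $\nu'=\sqrt\nu$, whose risk tends to zero along those $p$. By Theorem 1, this contradicts Assumption 1.

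Let $m=\lceil\log^2p\rceil$ and $\mu_1=\mu\sqrt m$, and let $\varphi$ be the standard normal density. Let $\omega(t)$ be the function
$$(e^{\mu_1t-\mu_1^2/2}-1)\,1\{|t|\le\log p\}$$
minus its mean under $\varphi$. For large $p$ we have $\|\omega\|_\infty\le1/\nu'$. The density $\varphi(1+\omega)$ is superpolynomially close to $N(\mu_1,1)$ in total variation.

Take every $\hat\mu$ in a grid of spacing $p^{-d-1}$ in $[1/\nu',1]$ and every integer $s\in[k,\sqrt p]$. For each pair, perform the following trial $p$ times.

1. Replace each entry $y$ by an independent draw from the density $\varphi(1+y\omega/\hat\mu)$.
2. Keep each element of $[p]$ with probability $k/s$. Replace every entry having an index that is not kept by a fresh $N(0,1)$ variable.
3. Make $m$ clones. Apply an independent random permutation of $[p]$ to each clone, in all modes, and run $D_0$ on it.
4. Declare success if the fraction of accepting runs exceeds the type I error of $D_0$ by $\eta/2$.

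Accept if any trial succeeds.

Under the null, the clones in each trial are independent standard Gaussian tensors. By Hoeffding's inequality a trial succeeds with probability at most $e^{-m\eta^2/2}$, which is superpolynomially small. The type I error therefore tends to zero.

Under an alternative $\mathbb P_{S^*,\mu^*}$, take $s=|S^*|$ and $|\hat\mu-\mu^*|\le p^{-d-1}$. The mode of $\mathrm{Bin}(s,k/s)$ is $k$, so a trial keeps exactly $k$ elements of $S^*$ with probability at least $1/(s+1)$. With probability $1-o(1)$, some trial does so. Consider the first one.

An entry with mean $\mu^*$ becomes a draw from $\varphi(1+\mu^*\omega/\hat\mu)$, and an entry with mean zero becomes exactly $N(0,1)$. So the output of step 1 is within $O(1/p)$ of $\mu_11_{S^*}^{\otimes d}+\mathcal Z$ in total variation. Up to this error, the permuted clones are independent samples from the alternative in (a). The trial thus succeeds with probability $1-o(1)$, uniformly over the alternatives in (2).

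**(b)** Put $\nu_1=\nu^{1/(d+1)}$, $k=\lfloor\sqrt p/\nu_1\rfloor$ and $\mu=\lambda/k^{d/2}$. For large $p$ we have $\mu\le1/\nu_1$. Applying one Haar orthogonal matrix in every mode maps problem (a), with gap sequence $\nu_1$, to problem (b). Independent matrices in the different modes give the asymmetric spike.

**(c)** Let $\mu'$ satisfy $\mathbb P(N(\mu',1)>0)=1/2+\mu$, so that $\mu'\le3/\nu\le1/\sqrt\nu$ for large $p$. Taking the signs of the entries with $a_1<\dots<a_d$ maps problem (a), with mean $\mu'$, to problem (c). ∎

*Proof of Corollary 1.* Adding noise and rescaling lowers $\lambda$, so we may assume that $\lambda=p^{d/4}/\nu$. Suppose that $\mathbb E\langle\hat x,x\rangle^2\ge\eta>0$ infinitely often. Then $\langle\hat x,x\rangle^2\ge\eta/2$ with probability at least $\eta/2$.

Given an instance of problem (b) at strength $\sqrt2\lambda$, make two clones $\mathcal Y_1$ and $\mathcal Y_2$. Compute $\hat x$ from $\mathcal Y_1$, and accept if $|\langle\mathcal Y_2,\hat x^{\otimes d}\rangle|>\log p$. Given $\hat x$, this inner product is $N(0,1)$ under the null and $N(\lambda\langle\hat x,x\rangle^d,1)$ under the alternative. The risk is at most $1-\eta/2+o(1)$, which contradicts Theorem 2(b) with gap sequence $\sqrt\nu$. ∎

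*Proof of Corollary 2.* Let $h=\sqrt{2\log p/p}$ and $\lambda=\Delta/h^3\le p^{3/4}/\nu$. Given a sample from (1) with $d=3$ and $x$ uniform, add the known tensor $\Delta\mathbf 1^{\otimes3}$.

Write $x_+=\max_ix_i$ and $x_-=\min_ix_i$. With probability $1-o(1)$ we have $x_\pm=\pm(1+o(1))h$ and $|\sum_ix_i|\le\log p$. Let $\Pi$ have rows $(\pi_i,1-\pi_i)$, where $\pi_i=(x_i-x_-)/(x_+-x_-)$. Both communities then have a pure node. Set
$$s=(x_+,x_-)^\top/h=(1,-1)^\top+o(1),\qquad e=(1,1)^\top.$$
Then $\Pi s=x/h$ and $\Pi e=\mathbf 1$. The observed tensor therefore follows the mixed-membership model with core $\mathcal S=\Delta(s^{\otimes3}+e^{\otimes3})$.

Both singular values of each matricization of $\mathcal S$ equal $(2^{3/2}+o(1))\Delta$. The matrix $[s,e]$ has singular values $\sqrt2+o(1)$, and the columns of $\Pi[s,e]=[x/h,\mathbf 1]$ are asymptotically orthogonal. Hence $\lambda_{\min}(\Pi^\top\Pi)=(1+o(1))p/(4\log p)$. So the model lies in $\mathcal F(\Delta)$ with probability $1-o(1)$.

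Suppose that $\widehat\Pi$ has row-wise error at most $1/\log p$. After centering, its first column is within $\sqrt p/\log p$ of one of the vectors $\pm(x-\bar x\mathbf 1)/(x_+-x_-)$, where $\bar x$ is the average entry of $x$. These vectors have norm of order $\sqrt{p/\log p}$. Normalizing the centered column thus gives $\hat x$ with $|\langle\hat x,x\rangle|=1-o(1)$. By Corollary 1, this event has probability $o(1)$ on average over $x$, which proves the claim. ∎
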